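\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
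\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[One-forms on ball quotients]{$L^p$-norms and mass equidistribution of one-forms on ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Iwaniec--Sarnak bound in the level aspect for the $L^p$-norm of every harmonic one-form on a compact congruence quotient of the complex $n$-ball of simplest type, for all even $p\le n$. We also prove that the mass of new one-forms equidistributes, with a power saving. No Hecke eigenform hypothesis is needed. Both results come from estimating the terms of the Siegel--Weil formula by Brascamp--Lieb inequalities over local fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge 4$ be an integer. We study how harmonic one-forms on arithmetic quotients of the complex $n$-ball $\mathbb{B}$ spread out as the level grows. The setting is the following. Let $F\ne\QQ$ be a totally real field and $E$ a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space over $E$ of dimension $N=n+1$, of signature $(n,1)$ at one real place $v_0$ and definite at the others, and put $G=\SU(V)$. Choose an $\mO_E$-lattice $L\subset V$ that is self-dual at every finite place split in $E$. An ideal $\n\subset\mO_F$, of absolute norm $|\n|$, defines principal congruence subgroups $K(\n)\subset G(\mA_f)$ and $\Gamma(\n)\subset G(F)$, and a compact quotient $X(\n)=\Gamma(\n)\backslash\mathbb{B}$. Pointwise norms are taken for a fixed invariant hermitian metric $\mathsf{g}$, and $L^p$-norms for the invariant \emph{probability} measure. Kazhdan \cite{Kaz77} showed that $X(\n)$ has non-zero holomorphic one-forms for suitable $\n$.

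Two basic problems about automorphic forms $f$ of growing level are relevant here. The first is the level analogue of the problem of Iwaniec and Sarnak \cite{IS95}, which asks when
\begin{equation}\label{eqn-IS}
\|f\|_p\ll_\eps |\n|^{\eps}\,\|f\|_2 .
\end{equation}
For modular curves and $p=4$, this is known on average by Blomer \cite{Blo13} and for dihedral forms by S.-C.~Liu \cite{Liu15}; see \cite{BK15} for weaker individual bounds. The optimal results in the eigenvalue aspect \cite{HK20,RW26} also concern $p=4$. The second problem, posed for modular curves by Kowalski, Michel and VanderKam \cite{KMV02}, asks whether the mass of a newform, pushed down to a fixed level, becomes uniformly distributed. The solution for modular curves \cite{Nel11,NPS14} uses the Hecke operators and the Fourier expansion at a cusp.

We address both problems for one-forms on $X(\n)$. Here is the geometric form of the first result; Theorem \ref{thm-main} is more general.

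\begin{thm}\label{thm-intro-Lp}
Let $p\le n$ be a positive even integer and $\eps>0$. Every harmonic one-form $\eta$ on $X(\n)$ satisfies
\[\|\eta\|_p\ll_\eps|\n|^{\eps}\,\|\eta\|_2 .\]
\end{thm}

\begin{rmk}
The bound holds for every vector in a space whose dimension can grow like a power of $|\n|$. We know of no earlier result of this kind, even for $p=4$. Some restriction on $p$ is necessary: the bound is false for $p>2n+4$ (Proposition \ref{prop-sharp}). We do not determine the critical exponent between these two ranges, and we do not know whether the factor $|\n|^\eps$ is needed.
\end{rmk}

\begin{rmk}
At a fixed level, Theorem \ref{thm-main} is uniform in the vector at infinity. Hence the whole closed subrepresentation of $L^2(\Gamma(\n)\backslash\SU(n,1))$ generated by a holomorphic one-form lies in $L^p$. Uniformity of this sort was considered for $\SL_2(\RR)$ by Bernstein and Reznikov \cite{BR99}, who bounded the $L^4$-norms of the $K$-types.
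\end{rmk}

The second result says that the Bergman metric of \emph{any} large space of one-forms is close to the invariant metric.

\begin{thm}\label{thm-intro-Bergman}
Let $\eta_1,\dots,\eta_d$ be orthonormal holomorphic one-forms on $X(\n)$, and let $\lambda_j\ge0$ with $\sum_j\lambda_j=1$. For $0<\kappa<\frac{n-3}{n+1}$,
\[\Big\|\sum_j\lambda_j\,\eta_j\otimes\overline{\eta_j}-\frac{\mathsf g}{n}\Big\|_2^2\ll_{\kappa,\eps}|\n|^\eps\Big(\sum_j\lambda_j^2\Big)^{\kappa}.\]
\end{thm}

\begin{cor}\label{cor-QUE}
Fix $\n_0$ with $\Gamma(\n_0)$ torsion-free, and let $\p\nmid\n_0$ be a prime. Let $\eta$ be a holomorphic one-form on $X(\n_0\p)$ with $\|\eta\|_2=1$ that is orthogonal to the forms coming from $X(\n_0)$. The pushforward of the probability measure $|\eta|^2$ to $X(\n_0)$ has a density $D_\eta$ with
\[\|D_\eta-1\|_2\ll_{\n_0,\eps}|\p|^{-\frac{n(n-3)}{2(n+1)}+\eps}.\]
\end{cor}

The proofs start from the fact, due to Bergeron--Millson--Moeglin \cite{BMM16} and Y.~Liu \cite{Liu21}, that holomorphic one-forms are theta lifts from $\U(1)$. Their work uses the endoscopic classification for unitary groups; Theorem \ref{thm-main}, which is about theta functions, does not. Theta lifts are better known as a source of \emph{large} values \cite{RS94,BM23,Men25}. Their mass equidistribution in the eigenvalue aspect has been proved on hyperbolic $4$-manifolds in \cite{dFS26}, and moments of theta sums with a fixed cut-off are studied in \cite{GMO26}.

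As in the inner product formula of Rallis \cite{Ral84,Li92}, the Siegel--Weil formula expresses the $2k$-th moment of a theta function $\theta_\phi$ as a sum of matrix coefficients of the Weil representation,
\[\|\theta_\phi\|_{2k}^{2k}=\sum_{\gamma\in\U(k)(F)}\langle\omega(\gamma)\phi^{\otimes k},\phi^{\otimes k}\rangle .\]
The usual decay estimates for matrix coefficients lose a power of the level. The key point is that on \emph{pure tensors} no such loss occurs. Each term is a multilinear form in $2k$ vectors. We apply the Cauchy--Schwarz inequality after dividing these vectors into two groups of $k$, in a way that depends on $\gamma$ and on the place. The outcome is that an arbitrary $\phi$ behaves essentially no worse than an unramified one. This is a non-archimedean case of the principle of Brascamp and Lieb \cite{BL76,Lie90} that Gaussians are extremal. Theorem \ref{thm-intro-Bergman} follows by combining this estimate with a Hilbert--Schmidt bound, in the spirit of the inequalities for orthonormal systems in \cite{FLLS14}.

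There is one complication. The group $\U(1)$ is not compact at split places, so $\phi\mapsto\theta_\phi$ has a large kernel, and the Brascamp--Lieb constants do not decay along the diagonal torus. In Section \ref{sec-theta} we recall the moment formula and choose a representative $\phi$ that involves few scales. Section \ref{sec-multi} contains the local inequalities and the summation over $\gamma$. The main theorems are proved in Section \ref{sec-forms}.

Notation: $\mA$ is the ad\`ele ring of $F$, and $[H]=H(F)\backslash H(\mA)$ carries the invariant probability measure. For a finite place $v$ of $F$ we write $\mO_v,\varpi_v,q_v$ for the integers, a uniformizer and the size of the residue field, and $E_v=E\otimes_FF_v$. The words split, non-split and inert refer to finite places. Let $\Nm=\Nm_{E/F}$ and let $T$ be the torus of elements of norm one. Implied constants depend only on $V$, $L$ and the exponents that appear.

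\section{Theta functions}\label{sec-theta}
This section sets up the Weil representation, derives the moment formula, and produces good representatives for theta functions of a given level.

\subsection{Weil representation}\label{subsec-Weil}
References for this subsection are \cite{Wei64,MVW87,Kud94}. Fix a non-trivial character $\psi$ of $\mA/F$ and $\delta\in E^\times$ of trace zero. For $a\in F^\times$, let $W_a$ be the line $E$ with the hermitian form $ax\bar y$. Let $W=W_{a_1}\oplus\dots\oplus W_{a_k}$. The space $W\otimes_EV=V^k$ has the symplectic form $\sum_i a_i\tr_{E/F}(\delta(x_i,y_i))$. It is preserved by $\U(V)$, and by $\U(W)\subset\mathrm{Res}_{E/F}\GL_k$ acting through $(\gamma x)_i=\sum_j\gamma_{ij}x_j$.

Let $\rho$ be the Schr\"odinger representation, with central character $\psi$, of the Heisenberg group of $V^k(\mA)$. Write $\mS_W$ for its Schwartz space and $\Theta$ for the theta functional. We abbreviate $\mS_{W_a}$ to $\mS_a$. All these objects are multiplicative in $W$. For $\Phi\in\mS_W$ put $\vartheta_\Phi(x)=\Theta(\rho(x)\Phi)$. Then
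\begin{equation}\label{eqn-norm}
\langle\Phi,\Phi'\rangle=\int_{[V^k]}\vartheta_\Phi(x)\overline{\vartheta_{\Phi'}(x)}\,dx .
\end{equation}
The Weil representation $\omega$ gives an action of $G(\mA)$ on $\mS_W$. For $\gamma\in\U(W)(F)$ we normalize the unitary operator $\omega(\gamma)$ by $\vartheta_{\omega(\gamma)\Phi}(\gamma x)=\vartheta_\Phi(x)$. It commutes with $G(\mA)$, and it is a tensor product of local operators $\omega_v(\gamma)$, each defined up to a scalar of modulus one.

\begin{dfn}
For $\phi\in\mS_a$ and $g\in[G]$, put $\theta_\phi(g)=\Theta(\omega(g)\phi)$. Let $\cA_a(\n)$ be the space of those $\theta_\phi$ that are right invariant under $K(\n)$.
\end{dfn}

Note that $\theta_{\omega(t)\phi}=\theta_\phi$ for $t\in T(F)=\U(W_a)(F)$.

For each finite $v$ choose a fractional ideal $M_{a,v}\subset E_v$, equal to $\mO_{E_v}$ for almost all $v$, such that $a\Nm(M_{a,v})=\mO_v$. This is impossible if $v$ is inert and $v(a)$ is odd, and then we require $a\Nm(M_{a,v})=\varpi_v\mO_v$ instead. Put $M_v=\bigoplus_iM_{a_i,v}$ and
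\[h_v(\gamma)=[M_v:M_v\cap\gamma M_v]=h_v(\gamma^{-1}),\qquad\gamma\in\U(W)(F_v).\]
We take local coordinates with respect to generators of the $M_{a_i,v}$, and use the following models.
\begin{itemize}
\item If $v$ is split, then $\U(W)(F_v)=\GL_k(F_v)$ acts on functions on $(F_v^N)^k$ by
\[\omega_v(\gamma)\Phi(x)=|\det\gamma|^{-N/2}\Phi(\gamma^{-1}x).\]
The group $G(F_v)=\SL_N(F_v)$ acts linearly, and $L$ corresponds to $\mO_v^N$.
\item If $v$ is non-split, then $V_v$ has an isotropic subspace of dimension
\[r=\lfloor (N-1)/2\rfloor\ge N/2-1 .\]
The associated mixed model consists of functions on $(E_v^r)^k$ with values in a Hilbert space, and $\omega_v(\gamma)\Phi(x)=u(\gamma)\Phi(\gamma^{-1}x)$ with $u(\gamma)$ unitary.
\end{itemize}

Valuations at the split places give a map $T(F)\to\bigoplus_{v\text{ split}}\ZZ$. Its kernel is the group $\mu$ of roots of unity of $E$. Its cokernel is a quotient of the class group of $E$; let $c$ be its order. Fix a finite set $S_0$ of finite places, large enough that:
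\begin{enumerate}
\item outside $S_0$, the elements $2$ and $\delta$ are units, $E/F$ and $\psi$ are unramified, and $L$ is self-dual;
\item $T(F)\to\bigoplus_{v\notin S_0\text{ split}}\ZZ$ is surjective;
\item $\prod_{v\notin S_0}\sum_{m\in\ZZ}q_v^{-N|m|/2}\le 3/2$.
\end{enumerate}

Let $v\notin S_0$ with $a\Nm(M_{a,v})=\mO_v$. The lattice $M_{a,v}L_v$ is then self-dual, so its fixed vectors under $\rho$ form a line. Let $\phi^\circ_{a,v}$ be a unit vector on this line. For $\Phi^\circ=\bigotimes_i\phi^\circ_{a_i,v}$ we have
\begin{equation}\label{eqn-sph}
|\langle\omega_v(\gamma)\Phi^\circ,\Phi^\circ\rangle|\le h_v(\gamma)^{-N/2}.
\end{equation}
Indeed, put $\mathcal L=M_v\otimes L_v$. The vectors $\rho(x)\omega_v(\gamma)\Phi^\circ$, for $x\in\mathcal L/(\mathcal L\cap\gamma\mathcal L)$, are $h_v(\gamma)^N$ orthonormal vectors whose inner products with $\Phi^\circ$ have the same modulus. Now use Bessel's inequality.

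\begin{lem}\label{lem-unr}
Let $v\notin S_0$, and let $K_v\subset G(F_v)$ be the stabilizer of $L_v$. If $v$ is inert and $v(a)$ is odd, then $\mS_{a,v}^{K_v}=0$. Otherwise $\mS_{a,v}^{K_v}$ lies in the span of the $T(F_v)$-translates of $\phi^\circ_{a,v}$.
\end{lem}

\begin{proof}
If $v$ is split, an invariant function on $F_v^N$ is a combination of indicator functions of balls, as required. If $v$ is inert, we may assume $v(a)\in\{0,1\}$. Let $e,e'\in L_v$ be isotropic with $(e,e')=1$, and use the mixed model of functions of $ye'$, $y\in E_v$. For $b\in\mO_v$, the transvection $x\mapsto x+b\delta(x,e)e$ lies in $K_v$ and acts by $\psi_v(uab\Nm y)$, where $u$ is a unit. So a $K_v$-fixed vector $\phi$ is supported on $y\in\mO_{E_v}$. Hence it is fixed by $\rho(\lambda e)$ for $\lambda\in a^{-1}\mO_{E_v}$. The vectors $e$ in question generate $L_v$. If $v(a)=0$, it follows that $\phi$ is fixed by $\rho(L_v)$. If $v(a)=1$, the commutator of $\rho(\lambda e)$ and $\rho(a^{-1}e')$ is a non-trivial scalar for some such $\lambda$, and so $\phi=0$.
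\end{proof}

\subsection{A result of Weil}
We state the convergent Siegel--Weil formula \cite[Th\'eor\`eme 5]{Wei65} without choosing a polarization. Recall that $V$ is anisotropic, as $F\neq\QQ$.

\begin{thm}[Weil]\label{thm-Weil}
Let $\mathbb W$ be a split hermitian space of dimension $2k<N$, and let $\U(V)(\mA)$ act linearly on the Schr\"odinger model $\mS_{\mathbb W}=\mS(V^k(\mA))$. For $\Psi\in\mS_{\mathbb W}$,
\[\int_{[\U(V)]}\Theta(\omega(g)\Psi)\,dg=\sum_Y\int_{[Y\otimes V]}\Theta(\rho(y)\Psi)\,dy,\]
where $Y$ runs over the maximal isotropic subspaces of $\mathbb W$. The sum converges absolutely.
\end{thm}

In a Schr\"odinger model adapted to $Y$, the term indexed by $Y$ is the value of $\Psi$ at $0$. So the right side is the usual Siegel Eisenstein series.

\begin{cor}\label{cor-moment}
Suppose that $W$ is anisotropic and $2k<N$. Let $\phi_i,\phi_i'\in\mS_{a_i}$, and put $\Phi=\bigotimes_i\phi_i$ and $\Phi'=\bigotimes_i\phi_i'$. Then
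\[\int_{[G]}\prod_{i=1}^k\theta_{\phi_i}\overline{\theta_{\phi'_i}}\,dg=\sum_{\gamma\in\U(W)(F)}\langle\omega(\gamma)\Phi,\Phi'\rangle ,\]
and
\[\langle\omega(\gamma)\Phi,\Phi'\rangle=\int_{[V^k]}\prod_{i=1}^k\vartheta_{\phi_i}(x_i)\overline{\vartheta_{\phi'_i}((\gamma x)_i)}\,dx .\]
\end{cor}

\begin{proof}
The second formula is \eqref{eqn-norm}. For the first, take $\mathbb W=W\oplus(-W)$ and $\Psi=\Phi\otimes\overline{\Phi'}$ in Theorem \ref{thm-Weil}. As $W$ is anisotropic, the subspaces $Y$ are the graphs of the elements of $\U(W)(F)$.

It remains to replace $[\U(V)]$ by $[G]$. By Fourier analysis on $[T]$, it suffices to see that $\sum_{x\in V^k}\Psi(g^{-1}x)$ is orthogonal to $\chi(\det g)$ for each character $\chi\neq1$ of $[T]$. After unfolding, the orbit of $x$ contributes a multiple of the integral of $\chi\circ\det$ over $[\U(x^\perp)]$. This integral vanishes because $x^\perp$ is a non-zero non-degenerate space.
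\end{proof}

\subsection{Folding lemma}
From now on $S=S_0\cup\{v:v\mid\n\}$ and $b_v=v(\n)+c$.

\begin{dfn}
Let $\mD_a(\n)\subset\mS_a$ be the space of vectors $\varphi\otimes\bigotimes_{v\notin S\cup\infty}\phi^\circ_{a,v}$ with the following property. For each split $v\in S$, the vector $\varphi$, as a function of $x_v\in F_v^N$, is supported on $\mO_v^N$ and is periodic under $\varpi_v^{b_v}\mO_v^N$. If $v(a)$ is odd at some inert $v\notin S$, we put $\mD_a(\n)=0$.
\end{dfn}

\begin{lem}\label{lem-fold}
There is a linear, $G(F\otimes\RR)$-equivariant map $\cA_a(\n)\to\mD_a(\n)$, $\theta\mapsto\phi(\theta)$, such that $\theta_{\phi(\theta)}=\theta$ and $\|\phi(\theta)\|^2\le2\|\theta\|_2^2$.
\end{lem}

\begin{proof}
By averaging, $\theta=\theta_\phi$ with $\phi$ fixed by $K(\n)$. By Lemma \ref{lem-unr} we may assume that $v(a)$ is even at all inert $v\notin S$, since otherwise $\theta=0$. That lemma and condition (2) on $S_0$ allow us to translate the summands of $\phi$ by $T(F)$ so that $\phi=\varphi\otimes\phi^\circ$, where $\phi^\circ=\bigotimes_{v\notin S\cup\infty}\phi_{a,v}^\circ$. Let $\mS'$ be the space of $K(\n)$-fixed vectors of this shape. It is stable under the group $\Lambda\subset T(F)$ of elements that are units outside $S$.

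Let $S_{\mathrm s}$ be the set of split places of $S$. View $\phi\in\mS'$ as a vector-valued function on $\prod_{v\in S_{\mathrm s}}(F_v^N\setminus0)$. This set is the disjoint union of the shells
\[\Omega_m=\prod_{v\in S_{\mathrm s}}\varpi_v^{m_v}(\mO_v^N\setminus\varpi_v\mO_v^N),\qquad m\in\ZZ^{S_{\mathrm s}}.\]
The group $\Lambda/\mu$ permutes the shells freely, through a subgroup of $\ZZ^{S_{\mathrm s}}$ containing $c\ZZ^{S_{\mathrm s}}$. Let $\Omega$ be a union of shells, one from each orbit, all with $0\le m_v<c$. Put
\[\phi^\flat=\frac{1}{|\mu|}\,\mathbf 1_\Omega\sum_{t\in\Lambda}\omega(t)\phi .\]
On $\Omega$, the term indexed by $t$ carries the factor $\prod_{v\in S_{\mathrm s}}|t_v|^{-N/2}$, and it vanishes unless every $|t_v|^{-1}$ is bounded in terms of $\phi$. At the non-split and real places, $T$ is compact. So the sum converges in the Schwartz space, and $\phi^\flat\in\mS'$. The principal congruence subgroup of level $\varpi_v^e$ of $\SL_N(\mO_v)$, $e\geq1$, is transitive on $x+\varpi_v^e\mO_v^N$ for primitive $x$. Therefore $\phi^\flat\in\mD_a(\n)$. We have $(\phi^\flat)^\flat=\phi^\flat$, and unfolding gives
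\[Q(\phi,\phi'):=\sum_{t\in\Lambda}\langle\omega(t)\phi,\phi'\rangle=|\mu|\,\langle\phi^\flat,\phi'^\flat\rangle .\]

Let $t\in T(F)$ have valuations $m_v$ at the split places $v\notin S$. By \eqref{eqn-sph}, the compression of $\omega(t)$ to $\mS'$ has the form $\beta(t)u_t$. Here $u_t$ is unitary and commutes with $\Lambda$, and $|\beta(t)|\le\prod_vq_v^{-N|m_v|/2}$. Corollary \ref{cor-moment} with $k=1$ gives
\begin{equation}\label{eqn-L2}
\|\theta_\phi\|_2^2=\sum_{t\in T(F)/\Lambda}\beta(t)\,Q(u_t\phi,\phi).
\end{equation}
The form $Q$ is positive semi-definite and $u_t$-invariant, so $|Q(u_t\phi,\phi)|\le Q(\phi,\phi)$. By condition (3) on $S_0$, the non-trivial cosets contribute at most $\frac12Q(\phi,\phi)$. Hence
\[\tfrac12|\mu|\,\|\phi^\flat\|^2\le\|\theta_\phi\|_2^2\le\tfrac32|\mu|\,\|\phi^\flat\|^2 .\]
The upper bound, applied to $\phi-\phi^\flat$, gives $\theta_{\phi^\flat}=\theta_\phi$. The lower bound shows that $\phi^\flat$ depends only on $\theta_\phi$. We take $\phi(\theta)=\phi^\flat$.
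\end{proof}

\section{Multilinear estimates}\label{sec-multi}
Our aim here is to bound the terms in Corollary \ref{cor-moment} uniformly on the spaces $\mD_a(\n)$. Throughout the section, we assume that one of the following holds:
\begin{enumerate}
\item[(I)] $a_1=\dots=a_k$;
\item[(II)] $k=2$ and $a_1/a_2$ is positive at $v_0$.
\end{enumerate}
In both cases $W$ is definite at $v_0$, hence anisotropic. No implied constant depends on the $a_i$.

For $\gamma\in\GL_k$ over a non-archimedean local field, let $\ell_1,\dots,\ell_{2k}$ be the linear forms $x_1,\dots,x_k,(\gamma x)_1,\dots,(\gamma x)_k$. For $I\subset\{1,\dots,2k\}$ of size $k$, let $\Delta_I$ be the determinant of $(\ell_i)_{i\in I}$. Absolute values are normalized, and the ring of integers has volume one. Then
\begin{equation}\label{eqn-minors}
\vol\{x:|\ell_i(x)|\le1\text{ for all }i\}=\big(\max_I|\Delta_I|\big)^{-1}.
\end{equation}
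We also apply the $\ell_i$ to $k$-tuples of vectors.

\subsection{Non-split places}

\begin{lem}\label{lem-nonsplit}
Let $v$ be non-split and $\gamma\in\U(W)(F_v)$. For non-negative functions $f_1,\dots,f_{2k}$ on $E_v^r$,
\[\int_{(E_v^r)^k}\prod_{i=1}^{2k}f_i(\ell_i(x))\,dx\le h_v(\gamma)^{-r}\prod_{i=1}^{2k}\|f_i\|_2 .\]
\end{lem}

\begin{proof}
For any $I$, the Cauchy--Schwarz inequality and a linear change of variables bound the integral by $(|\Delta_I||\Delta_{I^c}|)^{-r/2}\prod_i\|f_i\|_2$.

In our coordinates, the form on $W_v$ is given by a diagonal matrix $D$. If its entries do not all have the same absolute value, then $k=2$, $v$ is inert, and the entries have valuations $0$ and $1$. In that case $M_v$ is the set of vectors of integral norm. So $h_v(\gamma)=1$, and we take $I=\{1,2\}$.

Otherwise we claim that $|\Delta_I|=|\Delta_{I^c}|$ for all $I$. Up to sign, these determinants are complementary minors $\det\gamma_{A,B}$ and $\det\gamma_{A^c,B^c}$. Jacobi's identity says that
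\[\det\gamma_{A^c,B^c}=\pm\det\gamma\cdot\det(\gamma^{-1})_{B,A}.\]
The claim follows because $|\det\gamma|=1$ and $\gamma^{-1}=D^{-1}\,{}^t\bar\gamma D$. Finally, \eqref{eqn-minors} provides an $I$ with $|\Delta_I|=h_v(\gamma)$.
\end{proof}

\subsection{Split places}
Let $v$ be split, and drop it from the notation. By \eqref{eqn-minors}, or by the elementary divisor theorem,
\begin{equation}\label{eqn-hsplit}
h(\gamma)=|\det\gamma|^{-1}\max_I|\Delta_I|^2 .
\end{equation}
For $b\ge1$, let $\mathcal T_b$ be the set of matrices $\diag(\varpi^{m_1},\dots,\varpi^{m_k})$ with $0\le m_i\le b$.

\begin{lem}\label{lem-split}
Let $f_1,\dots,f_{2k}$ be non-negative functions supported on $\mO^N$ and periodic under $\varpi^b\mO^N$. For $\gamma\in\GL_k(F_v)$,
\[|\det\gamma|^{N/2}\int\prod_{i=1}^{2k}f_i(\ell_i(x))\,dx\le C(b\log q)^k\max_{t,t'\in\mathcal T_b}h(t'^{-1}\gamma t)^{-N/2}\prod_{i=1}^{2k}\|f_i\|_2,\]
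where $C$ depends only on $N$ and $k$.
\end{lem}

\begin{proof}
If $\|f_i\|_2=1$, then $f_i\le q^{Nb/2}$. Using the set $\mO^N$ and the sets $\{2^j<f_i\le2^{j+1}\}$ for $j\ge0$, we can bound $f_i$ by a sum $\sum_jc_j\mathbf 1_{A_j}$ with $\sum_jc_j\vol(A_j)^{1/2}\ll(b\log q)^{1/2}$. So it is enough to prove the inequality for indicator functions, without the factor $C(b\log q)^k$.

Let $f_i=\mathbf 1_{A_i}$ with $\vol(A_i)=q^{-Ns_i}$, where $s_i\in[0,b]$ is real. Keeping only the factors with $i\in I$, we bound the integral by $|\Delta_I|^{-N}\prod_{i\in I}\vol(A_i)$. Hence the left side is at most $|\det\gamma|^{N/2}q^{-Ng(s)}\prod_i\|f_i\|_2$, where
\[g(s)=\max_I\Big(\log_q|\Delta_I|+\sum_{i\in I}s_i\Big)-\frac12\sum_{i=1}^{2k}s_i .\]
Suppose that $m\in[0,b]^{2k}$ is integral. Let $t,t'\in\mathcal T_b$ be formed from its first and last $k$ coordinates. Then \eqref{eqn-hsplit} gives
\[|\det\gamma|^{N/2}q^{-Ng(m)}=h(t'^{-1}\gamma t)^{-N/2}.\]
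It therefore remains to find an integral $m\in[0,b]^{2k}$ with $g(m)\le g(s)$.

We use a rounding argument familiar from discrete convex analysis \cite{Mur03}. Let $I$ attain the maximum at $s$, and write $\ell_j=\sum_{i\in I}c_{ji}\ell_i$. Exchanging one element of $I$ shows that
\[s_i-s_j\ge\log_q|c_{ji}|\qquad(i\in I,\ 1\le j\le 2k).\]
The right sides lie in $\ZZ\cup\{-\infty\}$. So for $u\in[0,1)$ the integers $m_i(u)=\lfloor s_i+u\rfloor\in[0,b]$ satisfy the same inequalities. This means that the matrix $(\varpi^{m_i(u)-m_j(u)}c_{ji})$ is integral. Its $k\times k$ minors are then integral, which says that $I$ also attains the maximum at $m(u)$. Since $\int_0^1m(u)\,du=s$, we get $\int_0^1g(m(u))\,du=g(s)$. Some $m(u)$ has the required property.
\end{proof}

\subsection{Summation over rational points}
For a real place $v$, put $h_v=1$ if $W_v$ is definite. Otherwise we are in case (II), $v\ne v_0$, and we put $h_v(\gamma)=\gamma_{11}\overline{\gamma_{11}}\geq1$.

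\begin{lem}\label{lem-count}
Fix $s>k$ and $s'>k-1$. Let $s_v=s'$ for non-split $v\in S$, and $s_v=s$ for all other places. Uniformly in $x,y\in\U(W)(\mA_f)$,
\[\sum_{\gamma\in\U(W)(F)}\prod_vh_v(x^{-1}\gamma y)^{-s_v}\ll_\eps|\n|^\eps .\]
\end{lem}

\begin{proof}
Let $K_M\subset\U(W)(\mA_f)$ be the stabilizer of the lattices $M_v$, and give each of its factors volume one. A diagonal rescaling identifies each real factor of $\U(W)$ with the standard group $\U(k)$ or $\U(1,1)$. Let $\mathcal U$ be a fixed small neighborhood of $1$ in the product of these groups.

The sets $x^{-1}\gamma yK_M\mathcal U$ are pairwise disjoint. Indeed, if two of them meet, the characteristic polynomial of $\gamma_1^{-1}\gamma_2$ has coefficients in $\mO_E$ and is close to $(X-1)^k$ at every infinite place. So $\gamma_1^{-1}\gamma_2$ is unipotent, and it is trivial because $W$ is anisotropic. The function $\prod_vh_v^{-s_v}$ varies by a bounded factor on each of these sets. Hence the sum is
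\[\ll\prod_v\int_{\U(W)(F_v)}h_v(u)^{-s_v}\,du .\]

The real integrals converge, since on $\U(1,1)$ we have $h_v=\cosh^2t$ and Haar density $\sinh2t$. At a finite place the integral is at most $1+Cq_v^{k-1-s_v}$. To see this when $v$ is unramified and $M_v$ is self-dual up to scaling the form, use the Cartan decomposition. The double coset of a cocharacter $(\nu_1,\dots,\nu_k)$ has $h_v=q_v^{\sum|\nu_i|}$, and its volume is $\ll q_v^{\sum_{i<j}|\nu_i-\nu_j|}\le h_v^{k-1}$. At the other unramified places $\U(W)(F_v)$ stabilizes $M_v$, as we saw in Lemma \ref{lem-nonsplit}. At each of the finitely many ramified places there are only finitely many possibilities for $(W_v,M_v)$, and the same volume estimate gives convergence.

Since $s>k$, the product of the local integrals is $\ll C'^{|S|}\ll_\eps|\n|^\eps$.
\end{proof}

\begin{prop}\label{prop-majorant}
There is a function $B\ge0$ on $\U(W)(F)$ with the following properties.
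\begin{enumerate}
\item Let $\phi_i,\phi'_i\in\mD_{a_i}(\n)$. In case (II), assume that these vectors are fixed by $G(F_v)$ for all real $v\ne v_0$. Then
\[\Big|\Big\langle\omega(\gamma)\bigotimes_i\phi_i,\bigotimes_i\phi_i'\Big\rangle\Big|\le B(\gamma)\prod_i\|\phi_i\|\,\|\phi'_i\| .\]
\item If $2k/N<\sigma\le1$, then $\sum_\gamma B(\gamma)^\sigma\ll_{\sigma,\eps}|\n|^\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $B=\prod_vB_v$. For $v\in S$, let $B_v(\gamma)$ be the constant in Lemma \ref{lem-nonsplit} or in Lemma \ref{lem-split} (with $b=b_v$). At all other places let $B_v=h_v^{-N/2}$.

At a finite place outside $S$ the vectors have a common unramified factor, and we use \eqref{eqn-sph}. At a real place where $W_v$ is indefinite, the vectors fixed by $G(F_v)=\SU(N)$ are the multiples of the Gaussian. These vectors also factor off, and their matrix coefficient has modulus $h_v(\gamma)^{-N/2}$.

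What is left of each $\phi_i$ or $\phi'_i$ is a function of $(x_v)_{v\in S}$ with values in a Hilbert space. By \S\ref{subsec-Weil}, $\omega(\gamma)$ acts by the normalized linear change of variables, composed with a unitary operator on the values. Let $f_1,\dots,f_{2k}$ be the pointwise norms of our $2k$ functions. The remaining inner product is at most
\[\prod_{v\in S\text{ split}}|\det\gamma|_v^{N/2}\int\prod_{i=1}^{2k}f_i(\ell_i(x))\,dx .\]
Now integrate over one place at a time. Applying Lemma \ref{lem-nonsplit} or \ref{lem-split} at $v$ produces the factor $B_v(\gamma)$ and replaces each $f_i$ by its $L^2$-norm in the variable $x_v$. This preserves the support and periodicity conditions in the other variables. We obtain (1).

For (2), bound each maximum over $t,t'$ by the corresponding sum. Then apply Lemma \ref{lem-count} with $s=\sigma N/2>k$ and $s'=\sigma r\ge s-1>k-1$. The loss is
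\[\prod_{v\in S\text{ split}}O\big((b_v\log q_v)^k(b_v+1)^{2k}\big)\ll_\eps|\n|^\eps.\qedhere\]
\end{proof}

\section{One-forms on ball quotients}\label{sec-forms}
We now prove the bound for theta functions and deduce the statements of the introduction.

\subsection{Main result}

\begin{thm}\label{thm-main}
Let $2k<N$. For every $a\in F^\times$ and every $\theta\in\cA_a(\n)$,
\[\|\theta\|_{L^{2k}([G])}\ll_\eps|\n|^\eps\,\|\theta\|_{L^2([G])}.\]
\end{thm}

\begin{proof}
Take $W=W_a^{\oplus k}$, and let $\phi=\phi(\theta)$ be given by Lemma \ref{lem-fold}. By Corollary \ref{cor-moment} and Proposition \ref{prop-majorant} with $\sigma=1$,
\[\|\theta\|_{2k}^{2k}\le\|\phi\|^{2k}\sum_\gamma B(\gamma)\ll|\n|^\eps\|\theta\|_2^{2k}.\qedhere\]
\end{proof}

\begin{rmk}
Nothing was assumed about $\theta$ at the real places, and the signature of $V$ at $v_0$ played no role.
\end{rmk}

\subsection{Proof of Theorem \ref{thm-intro-Lp}}
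By strong approximation, a $(1,0)$-form $\eta$ on $X(\n)$ is given in a left invariant unitary frame by functions $\eta^{(1)},\dots,\eta^{(n)}$ on $[G]/K(\n)$. We call them its components. They satisfy $|\eta|^2=\sum_\alpha|\eta^{(\alpha)}|^2$, and they are invariant under $G(F_v)$ for real $v\ne v_0$. We need the following theorem; see \cite{BMM16} and \cite[Prop.~4.13 and Appendix D]{Liu21}.

\begin{thm}[Bergeron--Millson--Moeglin, Liu]\label{thm-BMM}
Let $H$ be the space of holomorphic one-forms on the tower of Shimura varieties of $\U(V)$. For $a\in F^\times/\Nm E^\times$, let $H_a\subset H$ be the span of the theta lifts from $\U(W_a)$, for all choices of splitting character. Then $H=\bigoplus_aH_a$, and no irreducible $\U(V)(\mA_f)$-module occurs in two summands. All $a$ with $H_a\ne0$ have the same sign at $v_0$.
\end{thm}

\begin{cor}\label{cor-dec}
There is an orthogonal decomposition
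\[H^0(X(\n),\Omega^1)=\bigoplus_aH_a(\n)\]
with $O(|\n|^\eps)$ non-zero summands, such that the forms in $H_a(\n)$ have components in $\cA_a(\n)$.
\end{cor}

\begin{proof}
The spaces $H_a$ are mutually orthogonal. Twisting a theta lift by a character of the determinant only changes the splitting character. So each $H_a$ is stable under multiplication by the indicator function of a connected component. Hence the decomposition stays orthogonal on the tower of neutral components, which is cofinal with the tower $X(\n)$. It is $G(\mA_f)$-stable, and we take $K(\n)$-invariants.

The integral over $[T]$ that defines a theta lift can be absorbed into the Schwartz function, because $[T]$ is compact. So the components lie in $\cA_a(\n)$. If $\cA_a(\n)\ne0$, then $a$ is a local norm at all finite places outside $S$, by Lemma \ref{lem-unr}. By Hasse's norm theorem there are at most $2^{|S|+[F:\QQ]}$ such classes.
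\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro-Lp}]
A harmonic one-form is the orthogonal sum of a holomorphic form and an antiholomorphic form, so we may assume that $\eta$ is holomorphic. Write $\eta=\sum_a\eta_a$ as in Corollary \ref{cor-dec}. Theorem \ref{thm-main}, applied to the components, gives $\|\eta_a\|_p\ll|\n|^\eps\|\eta_a\|_2\le|\n|^\eps\|\eta\|_2$. Now sum over the $O(|\n|^\eps)$ classes $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-intro-Bergman}}
Fix $\alpha,\beta\in\{1,\dots,n\}$. By Schur's lemma for the isotropy representation, the function $\sum_j\lambda_j\eta_j^{(\alpha)}\overline{\eta_j^{(\beta)}}$ has mean $\delta_{\alpha\beta}/n$ on $[G]$. We must bound its variance.

Choose one representative of each class in $F^\times/\Nm E^\times$, and write $\eta_j=\sum_a\eta_{j,a}$. There are $O(|\n|^\eps)$ pairs $(a,a')$ to consider. So it suffices to bound the variance of
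\[R=\sum_j\lambda_j\,\theta_{\phi_j}\overline{\theta_{\phi_j'}},\qquad\phi_j=\phi(\eta_{j,a}^{(\alpha)}),\quad\phi'_j=\phi(\eta_{j,a'}^{(\beta)}).\]
The space $W=W_a\oplus W_{a'}$ is in case (II), by Theorem \ref{thm-BMM}. The vectors $\phi_j,\phi'_j$ are fixed by $G(F_v)$ for real $v\neq v_0$, by the equivariance in Lemma \ref{lem-fold}. Put
\[\mathcal K(x,y)=\sum_j\lambda_j\,\vartheta_{\phi_j}(x)\overline{\vartheta_{\phi'_j}(y)},\qquad\Sigma=\sum_j\lambda_j^2 .\]
By Lemma \ref{lem-fold}, the linear maps $\eta_j\mapsto\phi_j$ and $\eta_j\mapsto\phi_j'$ have norm at most $\sqrt2$. Hence \eqref{eqn-norm} gives
\begin{equation}\label{eqn-HS}
\int_{[V^2]}|\mathcal K|^2\le4\Sigma .
\end{equation}
Expand $|R|^2=\sum_{j,l}\lambda_j\lambda_l\,\theta_{\phi_j}\theta_{\phi'_l}\overline{\theta_{\phi_l}\theta_{\phi'_j}}$ and apply Corollary \ref{cor-moment} with $k=2$. This is allowed because $N\ge5$. We get
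\[\|R\|_2^2=\sum_{\gamma\in\U(W)(F)}J_\gamma,\qquad J_\gamma=\int_{[V^2]}\mathcal K\big(x_1,(\gamma x)_2\big)\,\overline{\mathcal K\big((\gamma x)_1,x_2\big)}\,dx .\]

Antidiagonal elements $\gamma$ exist only if $a=a'$. In that case they are indexed by $T(F)^2$, and their total contribution is
\[\Big|\sum_{t\in T(F)}\int_{[V]}\mathcal K(x,tx)\,dx\Big|^2=\Big|\int_{[G]}R\,\Big|^2,\]
by Corollary \ref{cor-moment} with $k=1$. So in all cases the variance of $R$ is at most the sum of $|J_\gamma|$ over the $\gamma$ that are not antidiagonal.

For such a $\gamma$, both diagonal entries are non-zero, since they have the same norm. The maps $x\mapsto(x_1,(\gamma x)_2)$ and $x\mapsto((\gamma x)_1,x_2)$ then lie in $\GL_2(E)$, so they preserve the measure on $[V^2]$. The Cauchy--Schwarz inequality and \eqref{eqn-HS} give $|J_\gamma|\le4\Sigma$. On the other hand, Proposition \ref{prop-majorant} and $\sum_j\lambda_j=1$ give $|J_\gamma|\le4B(\gamma)$. Therefore the variance of $R$ is at most
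\[4\sum_\gamma\min(\Sigma,B(\gamma))\le4\Sigma^\kappa\sum_\gamma B(\gamma)^{1-\kappa}\ll|\n|^\eps\Sigma^\kappa,\]
where the last step uses $1-\kappa>4/N$. This proves Theorem \ref{thm-intro-Bergman}.\qed

\begin{proof}[Proof of Corollary \ref{cor-QUE}]
We may assume that $q=|\p|$ is large. By strong approximation, the deck group $\Gamma(\n_0)/\Gamma(\n_0\p)$ is $\SL_N(\FF_q)$ or $\SU_N(\FF_q)$. Its non-trivial irreducible complex representations have dimension $\gg q^n$ by \cite{LS74}.

Let $A$ be the average over the deck group of the orthogonal projections onto the translates of $\eta$. This operator is positive, has trace one, and commutes with the deck group. Its image contains no non-zero invariant vector. So each non-zero eigenvalue has multiplicity $\gg q^n$, and the eigenvalues $\lambda_j$ satisfy $\sum_j\lambda_j^2\ll q^{-n}$. If the $\eta_j$ form an orthonormal eigenbasis, then $D_\eta=\sum_j\lambda_j|\eta_j|^2$. Now take the trace in Theorem \ref{thm-intro-Bergman}.
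\end{proof}

\subsection{The range of exponents}

\begin{prop}\label{prop-sharp}
The bound of Theorem \ref{thm-intro-Lp} fails for $p>2n+4$.
\end{prop}

\begin{proof}
Choose $\n_0$ with $\Gamma(\n_0)$ torsion-free and with a non-zero form $\eta_0$ in some $H_a(\n_0)$. Let $\p\notin S_0$ be a split prime of norm $q$ not dividing $\n_0$. View a function $f$ on $\mathbb P^n(\FF_q)$ as a function on $\mO_\p^N\setminus\p\mO_\p^N$, and replace the factor $\phi^\circ_{a,\p}$ of each $\phi(\eta_0^{(\alpha)})$ by $f$. Nothing changes at the real places, so the resulting theta functions are the components of a holomorphic one-form on $X(\n_0\p)$.

In \eqref{eqn-L2}, formed at level $\n_0$, this replacement deletes the terms in which $t$ is not a unit at $\p$, and multiplies the other terms by $\|f\|^2$. The trivial coset still dominates. So the form is non-zero when $f\ne0$, and $\dim H^0(X(\n_0\p),\Omega^1)\ge q^n$.

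The sum of $|\eta_j|^2$ over an orthonormal basis has mean at least $q^n$. Hence there is a form $\eta$ with $\|\eta\|_2=1$ and $\|\eta\|_\infty^2\ge q^n/n$. By Cauchy's estimate, $|\eta|\ge\frac12\|\eta\|_\infty$ on a ball of fixed radius. The covering $X(\n_0\p)\to X(\n_0)$ has degree $\ll q^{n(n+2)}$. Thus $\|\eta\|_p^p\gg q^{np/2-n(n+2)}$, and the exponent is positive for $p>2n+4$.
\end{proof}

\begin{thebibliography}{FLLS14}

\bibitem[BK15]{BK15} J.~Buttcane and R.~Khan, \emph{$L^4$-norms of Hecke newforms of large level}, Math. Ann. 362 (2015).

\bibitem[BL76]{BL76} H.~J.~Brascamp and E.~H.~Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. 20 (1976).

\bibitem[Blo13]{Blo13} V.~Blomer, \emph{On the 4-norm of an automorphic form}, J. Eur. Math. Soc. 15 (2013).

\bibitem[BM23]{BM23} F.~Brumley and S.~Marshall, \emph{Concentration properties of theta lifts on orthogonal groups}, arXiv:2309.06433.

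\bibitem[BMM16]{BMM16} N.~Bergeron, J.~Millson and C.~Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem[BR99]{BR99} J.~Bernstein and A.~Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999).

\bibitem[dFS26]{dFS26} A.~de Faveri and Z.~Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.

\bibitem[FLLS14]{FLLS14} R.~Frank, M.~Lewin, E.~H.~Lieb and R.~Seiringer, \emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc. 16 (2014).

\bibitem[GMO26]{GMO26} J.~Griffin, J.~Marklof and T.~Osman, \emph{Limit laws for Siegel theta sums}, arXiv:2611.34514.

\bibitem[HK20]{HK20} P.~Humphries and R.~Khan, \emph{On the random wave conjecture for dihedral Maa\ss{} forms}, Geom. Funct. Anal. 30 (2020).

\bibitem[IS95]{IS95} H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

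\bibitem[Kaz77]{Kaz77} D.~Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977).

\bibitem[KMV02]{KMV02} E.~Kowalski, P.~Michel and J.~VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).

\bibitem[Kud94]{Kud94} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[Li92]{Li92} J.-S.~Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[Lie90]{Lie90} E.~H.~Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. 102 (1990).

\bibitem[Liu15]{Liu15} S.-C.~Liu, \emph{$L^4$-norms of the holomorphic dihedral forms of large level}, J. Number Theory 149 (2015).

\bibitem[Liu21]{Liu21} Y.~Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. 9 (2021).

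\bibitem[LS74]{LS74} V.~Landazuri and G.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).

\bibitem[Men25]{Men25} T.~Menes, \emph{Large values of Maass forms on hyperbolic Grassmannians in the volume aspect}, arXiv:2501.17613.

\bibitem[Mur03]{Mur03} K.~Murota, \emph{Discrete convex analysis}, SIAM, 2003.

\bibitem[MVW87]{MVW87} C.~Moeglin, M.-F.~Vign\'eras and J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem[Nel11]{Nel11} P.~Nelson, \emph{Equidistribution of cusp forms in the level aspect}, Duke Math. J. 160 (2011).

\bibitem[NPS14]{NPS14} P.~Nelson, A.~Pitale and A.~Saha, \emph{Bounds for Rankin--Selberg integrals and quantum unique ergodicity for powerful levels}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Ral84]{Ral84} S.~Rallis, \emph{Injectivity properties of liftings associated to Weil representations}, Compositio Math. 52 (1984).

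\bibitem[RS94]{RS94} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem[RW26]{RW26} \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.

\bibitem[Wei64]{Wei64} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).

\bibitem[Wei65]{Wei65} A.~Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).

\end{thebibliography}

\end{document}
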